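\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\fr}{\mathfrak}
\newcommand{\g}{\fr g}
\newcommand{\h}{\fr h}
\newcommand{\m}{\fr m}
\newcommand{\s}{\fr s}
\newcommand{\su}{\fr{su}}
\newcommand{\so}{\fr{so}}
\newcommand{\spp}{\fr{sp}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}

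\title[Geodesic orbit metrics on compact homogeneous spaces]{Classification of geodesic orbit metrics on all compact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the $G$-g.o. metrics on $G/H$ for every compact connected Lie group $G$ and every closed subgroup $H$. This extends the recent classification of Chen, Chen, Yan and Zhu for simple $G$, and gives a short new proof of it. Each such cometric is the sum of an invariant form on $\g$ and of explicit terms attached to simple ideals of $\h$ of nine types. We compute the exact number of parameters, prove that every left-invariant geodesic orbit metric on a compact Lie group is naturally reductive, and extend the classification to real reductive groups. The main tool is an extension theorem which removes most ideals of the isotropy algebra.
\end{abstract}
\maketitle
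\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a compact connected Lie group and let $H$ be a closed subgroup. An invariant Riemannian metric on $G/H$ is $G$-geodesic orbit, or $G$-g.o., when each of its geodesics is traced by a one-parameter subgroup of $G$~\cite{KV}. Chen, Chen, Yan and Zhu~\cite{CCYZ} recently classified these metrics for simple $G$. We remove this assumption, so that the ideals of the isotropy algebra may be embedded diagonally in any number of factors, including the center. Since a compact Riemannian manifold has a compact isometry group, the result covers all compact geodesic orbit manifolds.

Write $\g=\fr z\oplus\g_1\oplus\cdots\oplus\g_N$, where $\fr z$ is the center and the $\g_i$ are simple. Fix an invariant inner product $Q$ and put $\m=\h^\perp$. For a subspace $U\subset\g$, we denote by $X_U$ the orthogonal projection of $X$ to $U$. We identify $\m$ with the cotangent space at the origin and describe a metric by its cometric, which is a quadratic form on $\m$.

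We call a simple ideal $\s$ of $\h$ \emph{special} if it is contained in a single $\g_i$ and $(\g_i,\s)$ is isomorphic to a pair in Table~\ref{tab}. These pairs are those found by Chen, Nikolayevsky and Nikonorov~\cite{CNN} for simple isotropy. The last column defines a space $\QQ_\s$ of quadratic forms on $\g$.

\begin{table}[htbp]
\centering\small
\caption{The special ideals.}\label{tab}
\begin{tabular}{@{}lllll@{}}
\toprule
& $\g_i$ & $\s$ & Range & Basis of $\QQ_\s$\\
\midrule
1 & $\su(n)$ & $\su(k)$ & $n/2<k<n$ & none\\
2 & $\so(4k+2)$ & $\su(2k+1)$ & $k\ge2$ & none\\
3 & $\fr e_6$ & $\so(10)$ & & none\\
4 & $\su(2k+1)$ & $\spp(k)$ & $k\ge2$ & $|X_{\su(2k)}|^2$\\
5 & $\spp(k+1)$ & $\spp(k)$ & $k\ge1$ & $|X_{\spp(1)}|^2$\\
6 & $\so(2k+1)$ & $\su(k)$ & $k\ge3$ & $|X_{\so(2k)}|^2-\frac{\varepsilon}{k}|X_{\R J}|^2$\\
7 & $\so(n)$ & $\fr{spin}(7)$ & $9\le n\le11$ & $|X_{\so(8)}|^2$\\
8 & $\so(9)$ & $\g_2$ & & $|X_{\so(7)}|^2$\\
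9 & $\so(8)$ & $\g_2$ & & $|X_{\so(7)}|^2$, $|X_{\fr{spin}(7)}|^2$\\
\bottomrule
\end{tabular}
\end{table}

All embeddings are standard, and $\g_2$ in the table is the exceptional algebra. In row 5, $\spp(1)$ is the centralizer of $\s$ in $\g_i$. In row 6, $J$ spans the center of $\fr u(k)$, and $\varepsilon$ is $0$ for even $k$ and $1$ for odd $k$. The other subalgebras in the last column lie between $\s$ and $\g_i$. In rows 1--4, the centralizer of $\s$ in $\g_i$ has a one-dimensional center $\R z_\s$. Let $\fr t$ be the sum of $\fr z$ and the lines $\R z_\s$ belonging to the special ideals of $\h$ in rows 1--4.

\begin{maintheorem}\label{A}
Let $G$ be any compact connected Lie group and let $H$ be any closed subgroup. The cometrics of the $G$-g.o. metrics on $G/H$ are exactly those restrictions to $\m$ of the forms
\begin{equation}\label{main}
F(X)=\sum_{i=1}^Nc_i|X_{\g_i}|^2+\beta(X_{\fr t})+\sum_{\s}q_\s(X)
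\end{equation}
which are positive definite. Here $c_i\in\R$, $\beta$ is an arbitrary quadratic form on $\fr t$, the last sum runs over the special ideals of $\h$, and $q_\s\in\QQ_\s$.
\end{maintheorem}

Positivity is required only on $\m$, so some $c_i$ may be negative. For simple $G$, Theorem~\ref{A} is the main theorem of~\cite{CCYZ}. Our proof does not use that theorem.

\begin{maincorollary}\label{B}
If $\h$ has no special ideal, then every $G$-g.o. metric on $G/H$ is $G$-naturally reductive. A left-invariant metric on a compact connected Lie group is geodesic orbit if and only if it is naturally reductive.
\end{maincorollary}

To count parameters, let $\mathcal F$ consist of the algebras $\g_i$ and the centralizers $\spp(1)$ of the special ideals in row 5. Let $\rho$ be the number of simple ideals of $\h$ which either belong to $\mathcal F$ or are the graph of an isomorphism between two commuting members of $\mathcal F$. Put $\lambda=\dim\fr t-\dim(\fr t\cap\h)$.

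\begin{maincorollary}\label{C}
The $G$-g.o. cometrics on $G/H$ form an open convex cone in a vector space of dimension
\[
N+\sum_\s\dim\QQ_\s+\frac{\lambda(\lambda+1)}2-\rho.
\]
If $d=\dim\fr z$, this is at most $2N+(N+d)(N+d+1)/2$, and the bound is attained for all $N$ and $d$.
\end{maincorollary}

For $N=1$ and $d=0$, this is the bound three of~\cite{CCYZ}. Theorem~\ref{noncompact} extends Theorem~\ref{A} to real reductive groups. We do not treat nonreductive transitive groups, and in particular we do not classify the geodesic orbit nilmanifolds.

The proof runs as follows. Given an ideal $\fr r$ of $\h$, we try to extend a g.o. cometric from $\h^\perp$ to $\fr r^\perp$, keeping it constant along adjoint orbits. The Taylor coefficients of the extension are rational functions. If they have no poles, homogeneity forces the extension to be quadratic. We show that, once $\fr r$ contains the principal stabilizers, a pole can only come from a copy of $\su(2)$ acting on a slice as on $\mathbb H$. A trace identity places this copy in an ideal of a very restricted kind. The ideals of $\h$ which survive are described by a theorem of Losev~\cite{Lo1}, and they reduce the problem to~\cite{CNN} and to five elementary families.

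Earlier classifications restrict either $G$ or $H$. Besides~\cite{CCYZ,CNN}, they cover positive Euler characteristic~\cite{AN}, two isotropy summands~\cite{CN}, abelian isotropy~\cite{So1} and Ledger--Obata spaces~\cite{NN}. The second assertion of Corollary~\ref{B} was known for metrics on simple groups arising from flag manifolds~\cite{CCW} or from regular subgroups~\cite{So2}, and for the group $G_2$~\cite{So3}.

Several ideas below come from elsewhere. The linear space of cometrics is taken from~\cite{CCYZ}, and the Hamiltonian reading of the g.o. condition appears in~\cite{To,Jo}. In that reading, the g.o. cometrics are the quadratic elements of a Poisson center, which Knop~\cite{Kn} described by a little Weyl group. We do not use this description, but it motivated the argument. Slices of type $\mathrm{SL}_2$ on $\C^2\oplus\C^2$ play a similar role in Losev's computation of little Weyl groups~\cite{Lo2}. The trace method is due to Andreev, Vinberg and Elashvili~\cite{AVE}, and the comparison of real and complex strata follows Schwarz~\cite{Sc}.

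Section~\ref{sec2} collects the algebraic formulation and the results we quote. Section~\ref{sec3} proves the extension theorem, and Section~\ref{sec4} treats the pairs to which it leads. Theorem~\ref{A} and Corollary~\ref{C} are proved in Section~\ref{sec5}. Section~\ref{sec6} contains Corollary~\ref{B} and the noncompact case.

\section{Preliminaries}\label{sec2}

In this section, we linearize the problem and state the classification results on which we rely.

Write a quadratic form on $\m$ as $F(X)=Q(DX,X)$ with $D$ symmetric. By the geodesic lemma~\cite{KV}, a positive $\Ad(H)$-invariant form is a $G$-g.o. cometric if and only if
\begin{equation}\label{go}
[DX,X]\in[\h,X]
\end{equation}
for all $X\in\m$. Indeed, the geodesic with initial covector $X$ is the orbit of $\exp t(DX+Z)$, where $Z\in\h$, exactly when $[DX+Z,X]=0$. Let $\V(\g,\h)$ be the vector space of all quadratic forms satisfying \eqref{go} on $\m$, and put
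\[
\LL(\g,\h)=\{z\in\m:[z,X]\in[\h,X]\text{ for all }X\in\m\}.
\]

\begin{lemma}\label{basic}
Let $F$ be a quadratic form on $\m$, with operator $D$.
\begin{enumerate}
\item Condition \eqref{go} holds at $X$ if and only if $dF_X$ vanishes on $[\g,X]\cap\m$.
\item $F\in\V(\g,\h)$ if and only if $[DX,X]_\h$ and $d\psi_X([DX,X])$ vanish identically for all $H^0$-invariant polynomials $\psi$ on $\m$. Thus it suffices to check \eqref{go} on a nonempty open set.
\item If $F\in\V(\g,\h)$, then $D$ commutes with the action on $\m$ of the normalizer of $\h$ in $\g$.
\item A vector $z\in\m$ lies in $\LL(\g,\h)$ if and only if $Q(z,\cdot)^2\in\V(\g,\h)$. In that case $[\h,z]=0$.
\item If $\h'\subset\h$, then restriction maps $\V(\g,\h')$ to $\V(\g,\h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The orthogonal complement of $[\g,X]\cap\m$ is $\g_X+\h$, where $\g_X$ is the centralizer of $X$. This gives (1). The identities in (2) follow from \eqref{go} on any open set. Conversely, they say that $[DX,X]$ is a vector field on $\m$ whose flow preserves all invariants. Invariants separate the orbits of the compact group $H^0$, so the field is tangent to the orbits. For (3), pair \eqref{go} with an element $T$ of the normalizer. We obtain $Q(DX,[T,X])=0$ for all $X$, which means that $D$ commutes with $\ad T$. For the form in (4), condition \eqref{go} reads $Q(z,X)[z,X]\in[\h,X]$. The argument for (2), applied to the field $[z,X]$, gives the equivalence, and (3) gives $[\h,z]=0$. Finally, the operator of a restriction differs from the original operator by an element of $\h$, which proves (5).
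\end{proof}

\begin{lemma}\label{sum}
Let $(\g,\h)$ be an orthogonal direct sum of pairs $(\g^j,\h^j)$. Then $\V(\g,\h)$ is spanned by the spaces $\V(\g^j,\h^j)$ and the products $Q(z,\cdot)Q(z',\cdot)$ with $z,z'\in\bigoplus_j\LL(\g^j,\h^j)$.
\end{lemma}
\begin{proof}
The $\g^j$-component of \eqref{go} is $[\sum_kD_{jk}X_k,X_j]\in[\h^j,X_j]$. The $X_k$ are independent. Hence the condition says that $D_{jj}$ satisfies \eqref{go} and that $D_{jk}$ takes values in $\LL(\g^j,\h^j)$ for $k\ne j$. Now use the symmetry of $D$.
\end{proof}

\begin{theorem}[{\cite[Theorems 1, 2 and Table 1]{CNN}}]\label{cnn}
Let $\s$ be a proper simple subalgebra of a compact simple algebra $\g$. If $(\g,\s)$ is not in Table~\ref{tab}, then $\V(\g,\s)=\R Q$. Otherwise $\V(\g,\s)$ is spanned by $Q$, by $\QQ_\s$ and, in rows 1--4, by $Q(z_\s,\cdot)^2$.
\end{theorem}

The list in~\cite{CNN} is stated for irreducible metrics on the simply connected space. It applies to $Q+\epsilon F$ for $F\in\V(\g,\s)$ and small $\epsilon$, because the normal metric is irreducible~\cite[Chapter X]{KN} and irreducibility is an open condition on invariant metrics. By Lemma~\ref{basic}(4), the elements of rank one in $\V(\g,\s)$ determine $\LL(\g,\s)$. This space is $\R z_\s$ in rows 1--4 and zero in all other cases.

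Write $h^\vee$ for the dual Coxeter number. A proper simple subalgebra $\s\subset\g_i$ is called \emph{large} if it has Dynkin index one and $h^\vee(\g_i)<2h^\vee(\s)$. Every pair in Table~\ref{tab} has this property.

\begin{lemma}[{\cite[Corollary 3.8]{Lo1}}]\label{large}
If $\s,\s'$ are commuting large subalgebras of $\g_i$, then $(\g_i,\s\oplus\s')\cong(\spp(2n),\spp(n)\oplus\spp(n))$.
\end{lemma}

The \emph{essential part} $\fr e$ of $\h$ is the ideal generated by the Lie algebra of a principal stabilizer of $H$ on $\m$. We state Losev's classification for compact real forms.

\begin{theorem}[{\cite[Theorem 1.3 and Proposition 2.6]{Lo1}}]\label{losev}
Suppose that $\h$ contains no nonzero ideal of $\g$. Then $(\g,\fr e)$ is a direct sum of a pair with zero subalgebra and of pairs $(\g',\fr e')$ of the following kinds.
\begin{enumerate}
\item[(a)] Both $\g'$ and $\fr e'$ are simple.
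\item[(b)] The pair is one of
\begin{enumerate}
\item[(b1)] $(\su(n),\su(k)\oplus\su(n-k))$, $n/2\le k\le n-2$,
\item[(b2)] $(\spp(n),\spp(k)\oplus\spp(n-k))$, $n/2\le k<n$,
\item[(b3)] $(\spp(n),\spp(n-2)\oplus\spp(1)\oplus\spp(1))$, $n\ge3$,
\item[(b4)] $(\fr f\oplus\fr f,\operatorname{diag}\fr f)$, with $\fr f$ simple,
\item[(b5)] $(\spp(m)\oplus\spp(n),\spp(m-1)\oplus\operatorname{diag}\spp(1)\oplus\spp(n-1))$, $m\ge2$, $m\ge n\ge1$.
\end{enumerate}
\item[(c)] The algebra $\fr e'$ is not semisimple. The pair $([\g',\g'],[\fr e',\fr e'])$ is a direct sum of pairs from rows 1--4 of Table~\ref{tab} and of pairs \textup{(b1)} with $k>n/2$. The center of $\fr e'$ lies in the center of the centralizer of $[\fr e',\fr e']$ in $\g'$.
\end{enumerate}
In all cases, each simple ideal $\g_i$ of $\g'$ either is the projection of $\fr e'$, or contains a simple ideal $\s'$ of $\fr e'$ with Dynkin index one and $h^\vee(\g_i)\le2h^\vee(\s')$.
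\end{theorem}

The last sentence is read off from the table in~\cite{Lo1}. In the arXiv version, row 26 of that table is printed with $m>n$. The pair with $m=n$ is essential as well, and we have included it in (b5).

\section{Extension of \texorpdfstring{$G$}{G}-g.o. cometrics}\label{sec3}

In this section, we show that most ideals of $\h$ can be discarded. We may assume that $H$ is connected, since $\V(\g,\h)$ depends only on the Lie algebras.

Call a simple ideal $\s$ of $\h$ \emph{critical} if it lies in some $\g_i$, has Dynkin index one there, and satisfies
\[
h^\vee(\g_i)=2h^\vee(\s)-1.
\]
Let $\fr r$ be the sum of $\fr e$ and all critical ideals. The connected subgroup $R$ with Lie algebra $\fr r$ is closed. Indeed, it is the product of a semisimple normal subgroup of $H$ and the identity component of a principal stabilizer.

\begin{theorem}\label{ext}
The restriction map $\V(\g,\fr r)\to\V(\g,\h)$ is surjective.
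\end{theorem}

Put $\fr q=\h\ominus\fr r$. Then $\fr r^\perp=\m\oplus\fr q$ and $[\fr r,\fr q]=0$. We extend $Q$ and the projections complex linearly. A point $x\in\m_\C$ is called \emph{admissible} if there is a map $A$ with values in $\operatorname{Hom}(\fr q_\C,\g_\C)$, regular on a Zariski neighborhood of $x$, such that
\begin{equation}\label{lift}
[A(X)y,X]_\h=y\qquad(y\in\fr q_\C).
\end{equation}
The other points form a closed $H_\C$-invariant subvariety $\mathcal B$. Since \eqref{lift} is a linear system with polynomial coefficients, faithful flatness shows that a holomorphic solution near $x$ suffices for admissibility.

\begin{lemma}\label{adm}
A point $x\in\m_\C$ is admissible in each of the following cases.
\begin{enumerate}
\item Its $H_\C$-orbit has maximal dimension.
\item Its $H_\C$-orbit is closed and its stabilizer algebra $\fr l$ lies in $\fr r_\C$.
\end{enumerate}
\end{lemma}
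\begin{proof}
The image of $a\mapsto[a,X]_\h$ is the orthogonal complement in $\h_\C$ of the stabilizer algebra of $X$. On the set where the orbit dimension is maximal, this map has constant rank. The stabilizer algebras there lie in $\fr r_\C$, because this holds on the Zariski dense set of real principal points. So the image contains $\fr q_\C$, and (1) follows.

In case (2) the stabilizer is reductive. Choose an $\fr l$-invariant complement $W$ to $[\h_\C,x]$ in $\m_\C$, and a complement $\fr l'$ to $\fr l$ in $\h_\C$. For small $w\in W$, the map $\zeta\mapsto[x+w,\zeta]$ sends $\fr l$ into $W$ and sends $\fr l'$ isomorphically onto $\m_\C/W$. For $y\in\fr q_\C$, there is thus a unique $a\in\m_\C$ orthogonal to $W$ with
\[
Q(a,[x+w,\zeta])=Q(y,\zeta)\qquad(\zeta\in\fr l').
\]
Both sides vanish for $\zeta\in\fr l$, so $[a,x+w]_\h=y$. This solves \eqref{lift} holomorphically along $x+W$. We extend the solution equivariantly through the chart $(\zeta,w)\mapsto e^{\ad\zeta}(x+w)$ on $\fr l'\times W$.
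\end{proof}

\begin{proposition}\label{codim}
The variety $\mathcal B$ has codimension at least two in $\m_\C$.
\end{proposition}
\begin{proof}
By Lemma~\ref{adm}(1), $\mathcal B\ne\m_\C$. Suppose that it contains an irreducible hypersurface $Y$. Each orbit closure contains a unique closed orbit, and the stabilizers of closed orbits fall into finitely many conjugacy classes~\cite{Lu}. Hence there is a subgroup $L$ with the following property. The set $\Sigma$ of points whose associated closed orbit has type $H_\C/L$ meets $Y$ in a dense subset. Since $\mathcal B$ is closed and invariant, Lemma~\ref{adm}(2) gives $\fr l\not\subset\fr r_\C$.

\emph{Step 1. A real point.} By the Kempf--Ness theorem~\cite{KeN}, a closed orbit contains a vector $u+iv$ of minimal norm, whose stabilizer is the complexification of $H_u\cap H_v$. Minimality gives $v\perp[\h,u]$. Hence $H_u\cap H_v$ is the stabilizer of $u+tv$ for small $t>0$. We may therefore take $L=K_\C$, where $K=H_{X_0}$ for a real point $X_0\in\m$. Write
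\[
\m=[\h,X_0]\oplus W^K\oplus W_1,
\]
where $W=W^K\oplus W_1$ is the normal space of the orbit. A principal stabilizer algebra $\fr k_0$ of $K$ on $W_1$ is also one for $H$ on $\m$. Thus $\fr k_0\subset\fr r$, whereas $\fr k\not\subset\fr r$. In particular, $K^0$ acts nontrivially on $W_1$, and $n=\dim W_1\ge2$.

\emph{Step 2. Transitivity on a sphere.} Let $\mathcal N$ be the null cone of $L$ in $(W_1)_\C$. By Luna's slice theorem~\cite{Lu}, the inclusion $\Sigma\subset\m_\C$ is \'etale locally the inclusion
\begin{equation}\label{slice}
H_\C\times_L(W^K_\C\times\mathcal N)\subset H_\C\times_LW_\C.
\end{equation}
Hence $\mathcal N$ contains a hypersurface. Let $P$ be the product of the equations of its finitely many $K$-translates. Then $P\overline P$ is a nonconstant invariant whose zeros lie in $\mathcal N$. Its zero set in the categorical quotient of $(W_1)_\C$ is a single point, so that quotient has dimension one. It follows that $K^0$ is transitive on the unit sphere $S^{n-1}\subset W_1$.

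If $n=2$, then $K^0$ acts by rotations, and every nonzero vector of $(W_1)_\C$ has stabilizer algebra $(\fr k_0)_\C$. By \eqref{slice}, the points of $\Sigma$ outside a set of codimension two in $\m_\C$ have orbits of maximal dimension. They are admissible, which contradicts $Y\subset\mathcal B$.

Thus $n\ge3$. A finite cover of $K^0$ is a product $K_1\times K_2$ of compact connected groups, where $\fr k_1=\fr k\cap\fr r\supset\fr k_0$ and $\dim K_2>0$. The sphere is simply connected, so its isotropy group $K_0$ in this cover is connected and lies in $K_1$. Hence $S^{n-1}=(K_1/K_0)\times K_2$. A sphere is not a product of two closed manifolds of positive dimension, so $K_1=K_0$ and $K_2=\mathrm{SU}(2)$. We have proved that
\[
\fr k=\fr k_0\oplus\fr a,\qquad\fr a\cong\su(2),\qquad\fr a\cap\fr r=0,
\]
where $\fr a$ acts on $W_1\cong\mathbb H$ in the standard way.

\emph{Step 3. The algebra $\fr a$ lies in a critical ideal.} Let $(e,\eta,f)$ be a standard basis of $\fr a_\C$, with coroot $\eta$. The projection to $\m$ embeds $\g_{X_0}/\fr k$ in $W$. Hence the eigenvalues $\pm2$ of $\ad\eta$ on $(\g_{X_0})_\C$ are simple. Choose a Cartan subalgebra of $(\g_{X_0})_\C$ containing $\eta$. It is a Cartan subalgebra of $\g_\C$, and it preserves $\C e$ and $\C f$. Thus $\fr a$ is a root subalgebra of some $\g_i$. Its Dynkin index $j$ is $1$, $2$ or $3$, and $j=3$ occurs only in type $G_2$, where $h^\vee=4$.

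For a real $\fr a$-module $U$, put $I(U)=\frac12\operatorname{tr}(\eta^2|_{U_\C})$. Then $I(\fr k)=4$ and $I(W)=2$. As $\fr a$-modules, $\g\cong\h\oplus(\h/\fr k)\oplus W$. Hence $I(\g)=2I(\h)-2$, that is,
\begin{equation}\label{index}
j\,h^\vee(\g_i)=2\sum_\s j_\s h^\vee(\s)-1.
\end{equation}
Here $\s$ runs over the simple ideals of $\h$, and $j_\s\ge0$ is the Dynkin index of the projection $\fr a\to\s$. The right side is odd, so $j=1$. Since $\h\cap\g_i$ is an ideal of $\h$ containing $\fr a$, every $\s$ with $j_\s\ne0$ lies in $\g_i$. Additivity of the Dynkin index now shows that there is only one such $\s$, that $j_\s=1$, and that $\s$ has index one in $\g_i$. By \eqref{index}, $\s$ is critical. Thus $\fr a\subset\s\subset\fr r$, contrary to Step 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ext}]
Let $F\in\V(\g,\h)$ and $\m'=\m\oplus\fr q$. Since $[\fr r,\fr q]=0$, we have $[\g,\fr q]\perp\fr r$. Therefore
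\begin{equation}\label{indep}
[a,X+y]_{\fr r}=[a,X]_{\fr r}\qquad(a\in\g,\ X\in\m,\ y\in\fr q).
\end{equation}

We first construct a local extension. Choose an $H$-principal point $X_0\in\m$ at which $\dim\g_{X}$ is minimal on $\m$. For $X'\in\m'$, put
\[
\fr b_{X'}=\{a\in\g:[a,X']\in\m'\},\qquad\mathcal E_{X'}=[\fr b_{X'},X']=[\g,X']\cap\m'.
\]
By \eqref{indep}, $\fr b_{X+y}=[\fr r,X]^\perp$. Near $X_0$ we have $\fr r_X=\h_X$, so these spaces form an analytic vector bundle. Since $\h_{X_0}\subset\fr r$, the space $\mathcal E_{X_0}$ projects onto $\fr q$, and is thus transversal to $\m$. Following the vector fields $[a(X'),X']$, where $a$ is a section of $\fr b$, we see that every $X'$ near $X_0$ is $G$-conjugate to a nearby point of $\m$. Hence $\dim\g_{X'}$ is constant near $X_0$, and $\mathcal E$ is an analytic distribution of constant rank. It is involutive, because the bracket of two such fields is again tangent to $\m'$ and to the adjoint orbits.

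By Lemma~\ref{basic}(1), $dF$ vanishes on $\mathcal E\cap\m$. The Frobenius theorem and transversality give a unique analytic germ $\varphi$ at $X_0$ in $\m'$ which extends $F$ and is annihilated by $\mathcal E$. Dilations preserve $\mathcal E$, so uniqueness makes $\varphi$ homogeneous of degree two. Expand
\[
\varphi(X+y)=\sum_{j\ge0}\varphi_j(X,y),\qquad\varphi_0=F,
\]
where $\varphi_j$ is a homogeneous polynomial of degree $j$ in $y$. Its coefficients are homogeneous of degree $2-j$ in $X$.

We now show that these coefficients are polynomials. Let $x\in\m_\C\setminus\mathcal B$, and let $A$ solve \eqref{lift} on a Zariski neighborhood $U$ of $x$. By \eqref{indep}, the field $\xi=[A(X)y,X+y]$ on $U\times\fr q_\C$ is tangent to $\m'_\C$. The real points of $U$ are dense in $\m$, and over them the real and imaginary parts of $\xi$ lie in $\mathcal E$. Hence $\xi\varphi=0$. By \eqref{lift}, $\xi=\xi_0+\xi_1+\xi_2$, where $\xi_0$ is the Euler field of $\fr q$ and
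\[
\xi_1=[A(X)y,X]_\m+[A(X)y,y]_{\fr q},\qquad\xi_2=[A(X)y,y]_\m.
\]
The derivation $\xi_k$ raises the degree in $y$ by $k$. With $\varphi_{-1}=0$, we obtain
\[
j\varphi_j=-\xi_1\varphi_{j-1}-\xi_2\varphi_{j-2}\qquad(j\ge1).
\]
By induction, the coefficients of every $\varphi_j$ are rational functions which are regular on $U$. As $x$ was arbitrary, they are regular outside $\mathcal B$. By Proposition~\ref{codim}, they are polynomials.

A polynomial of negative degree is zero, so $\varphi_j=0$ for $j>2$. Thus $\varphi$ is a quadratic form on $\m'$ whose differential vanishes on $[\g,X']\cap\m'$ for $X'$ in an open set. By Lemma~\ref{basic}(1) and (2), $\varphi\in\V(\g,\fr r)$.
\end{proof}

\section{The reduced pairs}\label{sec4}

In this section, we describe $\V(\g,\fr r)$. We assume that $\h$ contains no nonzero ideal of $\g$.

\begin{lemma}\label{shape}
The pair $(\g,\fr r)$ is a direct sum of a pair with zero subalgebra and of pairs of kinds \textup{(a)}, \textup{(b)} and \textup{(c)}.
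\end{lemma}
\begin{proof}
Let $\s\subset\g_i$ be a critical ideal which is not contained in $\fr e$. It is large. Suppose that $\g_i$ contains another large simple ideal $\s'$ of $\h$. By Lemma~\ref{large}, $(\g_i,\s\oplus\s')$ is a quaternionic Grassmannian pair. It is a direct summand of $(\g,\h)$, since $\s\oplus\s'$ has zero centralizer in $\g_i$. Its principal stabilizer projects nontrivially to both ideals, so $\s\subset\fr e$, a contradiction. In particular, $\g_i$ contains no other critical ideal.

Suppose that $\fr e$ has nonzero projection to $\g_i$. This projection commutes with $\s$, so it is proper. Theorem~\ref{losev} gives a simple ideal $\s'$ of $\fr e$ in $\g_i$, of index one, with $h^\vee(\g_i)\le2h^\vee(\s')$. Since $h^\vee(\g_i)$ is odd, $\s'$ is large. This has just been excluded. Hence $(\g_i,\s)$ is a direct summand of $(\g,\fr r)$ of kind (a), and the other summands are given by Theorem~\ref{losev}.
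\end{proof}

\begin{lemma}\label{center}
Put $\fr d=[\fr r,\fr r]$. The restriction map $\V(\g,\fr d)\to\V(\g,\fr r)$ is surjective.
\end{lemma}
\begin{proof}
Consider the ideals $\g_i$ occurring in summands of kind (c). Each contains a special ideal of $\fr d$ from rows 1--4, whose vector $z_\s$ we denote by $z_i$. The center $\fr c$ of $\fr r$ lies in $\fr z\oplus\bigoplus_i\R z_i$. By Theorem~\ref{cnn},
\begin{equation}\label{linear}
[z_i,X]\in[\fr d,X]\qquad(X\in\fr d^\perp).
\end{equation}
Hence $[\fr r,X]=[\fr d,X]$ for these $X$. The space $\fr p_i=[z_i,\g]\subset\fr r^\perp$ is one of the Hermitian symmetric isotropy modules $\C^k\otimes\C^{n-k}$, $\Lambda^2\C^{2k+1}$, $\C^{16}$ and $\C^{2k}$. In each case it is irreducible under the sum of $\fr d\cap\g_i$ and its centralizer in $\g_i$. This sum contains $z_i$ and normalizes $\fr r$.

Let $D$ be the operator of an element of $\V(\g,\fr r)$. By Lemma~\ref{basic}(3), $D$ commutes with $\ad\fr c$, preserves $\fr p_i$, and acts there by a scalar $b_i$. Extend $D$ by zero on $\fr c$. Let $X\in\fr r^\perp$ and $t=t_0+\sum_it_iz_i\in\fr c$, with $t_0\in\fr z$. Then
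\[
[D(X+t),X+t]=[DX,X]-D[t,X]=[DX,X]-\sum_ib_it_i[z_i,X].
\]
By \eqref{go} and \eqref{linear}, this lies in $[\fr d,X]=[\fr d,X+t]$.
\end{proof}

\begin{lemma}\label{five}
For a pair $(\g',\fr e')$ of kind \textup{(b)}, every element of $\V(\g',\fr e')$ is the restriction of a form \eqref{main} for that pair. The space $\LL(\g',\fr e')$ is zero, except in case \textup{(b1)} with $k>n/2$, where it is contained in $\R z_{\su(k)}$.
\end{lemma}
\begin{proof}
Outside (b1), the isotropy module has no fixed vector, so $\LL=0$ by Lemma~\ref{basic}(4).

In case (b1), the isotropy module is $\R z\oplus(\C^k\otimes\C^{n-k})$, where $z$ spans the center of the normalizer. The two summands are irreducible and inequivalent under the normalizer. Hence $\V\subset\operatorname{span}(Q,Q(z,\cdot)^2)$ and $\LL\subset\R z$. If $k>n/2$, then $\su(k)$ is special and we are done. If $k=n/2$, take the off-diagonal vector $X$ whose upper right block is the identity. This block of $[z,X]$ has nonzero trace, whereas it is traceless for all elements of $[\fr e',X]$. Thus $z\notin\LL$ and $\V=\R Q$.

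In cases (b2) and (b4), the isotropy module is irreducible. In case (b3), it is the sum of three inequivalent irreducible off-diagonal blocks, and the bracket of any two is a nonzero subspace of the third. Take $X$ and $Y$ in different blocks, on which $D$ has eigenvalues $a$ and $b$. Condition \eqref{go} at $X+Y$ places $(a-b)[X,Y]$ in the sum of these two blocks. Hence $a=b$, and $\V=\R Q$.

In case (b5), the isotropy module is $\mathbb H^{m-1}\oplus\spp(1)\oplus\mathbb H^{n-1}$. Its nonzero summands are irreducible and inequivalent. The ideal $\spp(m-1)$ is special, and its form in row 5 restricts to a nonzero form supported on the middle summand. The forms $|X_{\spp(m)}|^2$ and $|X_{\spp(n)}|^2$ are supported on the first two and the last two summands, respectively. Together, these forms span all invariant quadratic forms.
\end{proof}

\section{The classification and the number of parameters}\label{sec5}

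In this section, we assemble the preceding results. By Lemma~\ref{large}, each $\g_i$ contains at most one special ideal, unless $\h\cap\g_i=\spp(1)\oplus\spp(1)\subset\spp(2)=\g_i$. In this exceptional case both forms in row 5 vanish on $\m$.

\begin{proof}[Proof of Theorem~\ref{A}]
We first show that $\V(\g,\h)$ consists of the restrictions of the forms \eqref{main}. Let $X\in\m$, and let $\s\subset\g_i$ be special. Then $X_{\g_i}\perp\s$. By Theorem~\ref{cnn}, the brackets with $X$ of $z_\s$ and of the gradient of $q_\s$ lie in $[\s,X]$. The vectors $X_{\g_i}$ and the center $\fr z$ commute with $X$. Hence the gradient of \eqref{main} at $X$ has bracket with $X$ in $[\h,X]$. This gradient differs from the gradient of the restriction by an element of $\h$, so \eqref{go} holds.

Conversely, let $F\in\V(\g,\h)$. Dividing by the largest ideal of $\g$ contained in $\h$ changes neither $\V(\g,\h)$ nor the restrictions of \eqref{main}. We may therefore assume that this ideal is zero. By Theorem~\ref{ext} and Lemma~\ref{center}, $F$ extends to an element of $\V(\g,\fr d)$. By Lemma~\ref{shape}, $(\g,\fr d)$ is an orthogonal direct sum of $(\fr z,0)$, of pairs $(\g_i,0)$, and of pairs of kinds (a) and (b). For $(\g_i,0)$, Lemma~\ref{basic}(3) and (4) give $\V=\R Q$ and $\LL=0$. Theorem~\ref{cnn} and Lemma~\ref{five} treat the other two kinds. Every special ideal of $\fr d$ is a special ideal of $\h$. Lemma~\ref{sum} now shows that $F$ is the restriction of a form \eqref{main}.

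It remains to check invariance under $\Ad(H)$ when $H$ is disconnected. An element of $H$ fixes $\fr z$ and acts on each $\g_i$ by an inner automorphism. Apart from the exceptional case above, it preserves the special ideal $\s\subset\g_i$. In rows 4--8, the subalgebras in the last column of Table~\ref{tab} are determined by $\s$ and the defining representation, so they are preserved. In row 9, the normalizer of $G_2$ in $\mathrm{SO}(8)$ is $\{\pm I\}G_2$. In rows 1--4, the vector $z_\s$ is sent to $\pm z_\s$. It is a multiple of a fundamental coweight which is not self-dual, so it is not conjugate to $-z_\s$. Thus all the restrictions are invariant, and the geodesic lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
The cometrics are the positive elements of $\V(\g,\h)$, which contains $Q$. We must determine the parameters for which \eqref{main} vanishes on $\m$.

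The complement in $\g_i$ of the projection of $\h$ lies in $\m$. If $\g_i$ contains no special ideal, this gives $c_i=0$ unless $\h$ projects onto $\g_i$. If $\g_i$ contains a special ideal $\s$, then $\m$ contains the complement in $\g_i$ of the normalizer of $\s$. There $X_{\fr t}$ and the form in row 5 vanish, while $Q$ and the forms of any other row remain independent. Hence $c_i=0$, and $q_\s=0$ outside row 5. We are left with
\[
F(X)=\sum_{\fr f\in\mathcal F_0}c_{\fr f}|X_{\fr f}|^2+\beta(X_{\fr t}),
\]
where $\mathcal F_0$ consists of the $\g_i$ onto which $\h$ projects and the algebras $\spp(1)$ of row 5. The direct sum $\fr w=\fr t\oplus\bigoplus_{\mathcal F_0}\fr f$ is normalized by $\h$. The projection of $\m$ to $\fr w$ is $\fr w\ominus\h_1$, where $\h_1=\h\cap\fr w$ is an ideal of $\h$.

If $\h_1$ does not project onto $\fr f$, then $c_{\fr f}=0$. Otherwise a simple ideal $\s$ of $\h_1$ projects onto $\fr f$. Let $\fr f_1,\ldots,\fr f_j$ be the members of $\mathcal F_0$ to which $\s$ projects nontrivially. Take $0\ne\sigma\in\s$, with components $\sigma_k\in\fr f_k$, and put $w_k=|\sigma_k|^2$. For $k\ne l$, the vector $\sigma_k/w_k-\sigma_l/w_l$ is orthogonal to $\h_1$. Therefore
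\[
c_{\fr f_k}/w_k+c_{\fr f_l}/w_l=0.
\]
All these coefficients vanish if $j\ge3$, or if one of the projections is not onto. The remaining ideals $\s$ are those counted by $\rho$. Each contributes one free coefficient, and the resulting form does vanish on $\m$. After subtracting these forms, we find that $\beta$ must vanish on the projection of $\m$ to $\fr t$. That projection is $\fr t\ominus(\fr t\cap\h)$ and has dimension $\lambda$. This proves the formula.

Suppose that $j$ of the ideals $\g_i$ contribute a line to $\fr t$. Table~\ref{tab} bounds the dimension by $3N-j+(j+d)(j+d+1)/2$, which is nondecreasing in $j$. Taking $j=N$ gives the stated bound. It is attained by the product of a $d$-dimensional torus and $N$ copies of $\mathrm{SU}(5)/\mathrm{Sp}(2)$.
\end{proof}

\section{Natural reductivity and noncompact transitive groups}\label{sec6}

In this section, we apply the classification to compact Lie groups and then pass to other real forms.

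\begin{proof}[Proof of Corollary~\ref{B}]
Without special ideals, \eqref{main} is an invariant form $Q(PX,X)$ on $\g$. For $X\in\m$, we have $[PX,X]=0$ and $PX\equiv DX$ modulo $\h$. Thus $P\m$ is an $\Ad(H)$-invariant complement to $\h$ in which every vector generates a geodesic. This is natural reductivity.

Now let $K$ be a compact connected Lie group with a left-invariant g.o. metric, and let $G$ be its connected isometry group. Then $\g=\fr k\oplus\h$ as vector spaces. By Ozeki's theorem~\cite{Oz}, in the form stated by Koszul~\cite{Ko}, $\g$ is a direct sum of ideals $\fr b_1\oplus\fr b_2$ such that the projection to $\fr b_2$ maps $\h$ isomorphically onto $\fr b_2$. Suppose that a simple ideal $\s$ of $\h$ lies in some $\g_i$. Then $\g_i\subset\fr b_2$ and $\s$ is an ideal of $\fr b_2$, so $\s=\g_i$. Hence $\h$ has no special ideal, and the first assertion applies. The converse holds for every naturally reductive metric.
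\end{proof}

Finally, let $G$ be the identity component of a real reductive algebraic group, and let $H$ be compact. Choose a Cartan decomposition $\g=\fr k\oplus\fr p$ with $H\subset K$. The compact dual $G_u\supset H$ has Lie algebra $\g_u=\fr k\oplus i\fr p$. An invariant inner product on $\g_u$ with $\fr k\perp i\fr p$ induces a nondegenerate invariant form $Q$ on $\g$, and we again put $\m=\h^\perp$.

Call an ideal $\s$ of $\h$ special if it is special in $\g_u$. The Cartan involution fixes $\s$, so the simple ideal of $\g_u$ containing $\s$ is dual to a simple ideal $\g_\s$ of $\g$. Define $\fr t\subset\g$ as before, using the center of $\g$ and the centralizers of these ideals.

\begin{theorem}\label{noncompact}
In this setting, the $G$-g.o. cometrics on $G/H$ are the positive definite restrictions to $\m$ of the forms
\[
F_0(X)+\beta(X_{\fr t})+\sum_\s F_\s(X_{\g_\s}).
\]
Here $F_0$ is an invariant quadratic form on $\g$, $\beta$ is any quadratic form on $\fr t$, and $F_\s$ is any real form in the complex span of $Q|_{\g_\s}$, of $\QQ_\s$ and, in rows 1--4, of $Q(z_\s,\cdot)^2$.
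\end{theorem}
\begin{proof}
Condition \eqref{go} and Lemma~\ref{basic}(2) use only the nondegeneracy of $Q$ and the compactness of $H$. The identities in that lemma are linear in $F$ and depend only on the complexified pair. Hence $\V(\g,\h)\otimes\C=\V(\g_u,\h)\otimes\C$. By Section~\ref{sec5}, this space consists of $\Ad(H)$-invariant forms. It is spanned by the restrictions of the invariant forms on $\g_\C$, of the forms on $\fr t_\C$, and of the spaces $\V(\g_\s,\s)\otimes\C$. Each of these spaces is stable under conjugation with respect to $\g$. Taking real parts proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} D. V. Alekseevsky and Yu. G. Nikonorov, \emph{Compact Riemannian manifolds with homogeneous geodesics}, SIGMA \textbf{5} (2009), 093.

\bibitem{AVE} E. M. Andreev, E. B. Vinberg and A. G. Elashvili, \emph{Orbits of greatest dimension in semi-simple linear Lie groups}, Funct. Anal. Appl. \textbf{1} (1967), 257--261.

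\bibitem{CCW} H. Chen, Z. Chen and J. A. Wolf, \emph{Geodesic orbit metrics on compact simple Lie groups arising from flag manifolds}, C. R. Math. \textbf{356} (2018), 846--851.

\bibitem{CCYZ} H. Chen, Z. Chen, Z. Yan and F. Zhu, \emph{Classification of $G$-g.o. metrics on compact homogeneous spaces $G/H$ with $G$ simple}, preprint, arXiv:2611.15336 (2026).

\bibitem{CNN} Z. Chen, Y. Nikolayevsky and Yu. G. Nikonorov, \emph{Compact geodesic orbit spaces with a simple isotropy group}, Ann. Global Anal. Geom. \textbf{63} (2023), 7, arXiv:2009.06329.

\bibitem{CN} Z. Chen and Yu. G. Nikonorov, \emph{Geodesic orbit Riemannian spaces with two isotropy summands. I}, Geom. Dedicata \textbf{203} (2019), 163--178.

\bibitem{Jo} B. Jovanovi\'c, \emph{Geodesic flows on Riemannian g.o. spaces}, Regul. Chaotic Dyn. \textbf{16} (2011), 504--513.

\bibitem{KeN} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979, 233--243.

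\bibitem{Kn} F. Knop, \emph{Weylgruppe und Momentabbildung}, Invent. Math. \textbf{99} (1990), 1--23.

\bibitem{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of Differential Geometry. II}, Interscience, 1969.

\bibitem{Ko} J.-L. Koszul, \emph{Variante d'un th\'eor\`eme de H. Ozeki}, Osaka J. Math. \textbf{15} (1978), 547--551.

\bibitem{KV} O. Kowalski and L. Vanhecke, \emph{Riemannian manifolds with homogeneous geodesics}, Boll. Un. Mat. Ital. B (7) \textbf{5} (1991), 189--246.

\bibitem{Lo1} I. V. Losev, \emph{Computation of the Cartan spaces of affine homogeneous spaces}, Sb. Math. \textbf{198} (2007), 1407--1431. Numbering as in arXiv:math/0606101.

\bibitem{Lo2} I. V. Losev, \emph{Computation of Weyl groups of $G$-varieties}, Represent. Theory \textbf{14} (2010), 9--69.

\bibitem{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973), 81--105.

\bibitem{NN} Y. Nikolayevsky and Yu. G. Nikonorov, \emph{On invariant Riemannian metrics on Ledger--Obata spaces}, Manuscripta Math. \textbf{158} (2019), 353--370.

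\bibitem{Oz} H. Ozeki, \emph{On a transitive transformation group of a compact group manifold}, Osaka J. Math. \textbf{14} (1977), 519--531.

\bibitem{Sc} G. W. Schwarz, \emph{Lifting smooth homotopies of orbit spaces}, Publ. Math. IH\'ES \textbf{51} (1980), 37--135.

\bibitem{So1} N. P. Souris, \emph{On a class of geodesic orbit spaces with abelian isotropy subgroup}, Manuscripta Math. \textbf{166} (2021), 101--129.

\bibitem{So2} N. P. Souris, \emph{Einstein Lie groups, geodesic orbit manifolds and regular Lie subgroups}, Commun. Contemp. Math. \textbf{27} (2025), 2350068.

\bibitem{So3} N. P. Souris, \emph{Geodesic orbit metrics on the compact Lie group $G_2$}, Proc. Amer. Math. Soc. (2025), arXiv:2507.11125.

\bibitem{To} G. Z. T\'oth, \emph{On Lagrangian and Hamiltonian systems with homogeneous trajectories}, J. Phys. A \textbf{43} (2010), 385206.

\end{thebibliography}
\end{document}
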